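\documentclass[10pt, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\hU}{\widehat{\mathcal U}}
\newcommand{\hW}{\widehat{\mathcal W}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BSG}{\mathrm{BSG}}
\newcommand{\BJ}{\mathrm{BJ}}
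\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BAut}{BAut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Exit}{Exit}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Framed $\mathbb E_n$-algebras and the image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which features of an oriented manifold can prevent a topological field theory on $\RR^n$ from being placed on it? We answer this question, away from the prime $2$, for arbitrary $\EE_n$-algebras of observables. For every odd prime $p$ and every $n\ge 3$ we construct Adams operations on the $p$-completed framed little $n$-disks operad, and we show that the rotation action on the little disks factors through an unstable form of the image of $J$. We deduce that, once $2$ is inverted, the category of locally constant factorization algebras on a closed oriented manifold is a homotopy invariant, and that the universal framing anomaly consists exactly of the Euler characteristic and the Spivak fibration. The proof combines the Galois symmetry of complex configuration spaces with a description of the orthogonal groups as homotopy orbits of the unitary groups.
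\end{abstract}

\maketitle

\section{Introduction}

The local observables of a topological field theory on $\RR^n$ form an algebra over the little $n$-disks operad $\EE_n$. Any such algebra can be spread out over a parallelized $n$-manifold. On a general oriented manifold one has to contend with the action of $\SO(n)$ on the operad, and the resulting obstruction is the \emph{framing anomaly}. Elliott and Gwilliam \cite{EG} analyzed it for perturbative theories of AKSZ type, and placed it in a group whose summands are labelled by Pontryagin classes. Here we study the common source of all these anomalies, the rotation action itself. We do not assume that the algebra is perturbative, or that it has characteristic zero. We find that, away from the prime $2$, the rotation action is governed by the $J$-homomorphism.

An oriented vector bundle $V$ of rank $n$ determines a bundle of operads $\EE_V$. Its binary operations form the sphere bundle of $V$, which is classified by a map to $\BSG(n)$, where $\mr{SG}(n)$ is the monoid of degree one self-maps of $S^{n-1}$. The higher operations and their compositions are built from the linear structure of $V$. Our main theorem says that they remember very little of it. A hat denotes completion at $p$, and $\Aut_1$ denotes the identity component of a space of automorphisms.

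\begin{theorem}\label{main}
Let $p$ be an odd prime and let $n\ge 3$.
\begin{enumerate}
\item For every $k\in\ZZ_p^\times$, the $p$-completed framed little $n$-disks operad has an automorphism that induces an unstable Adams operation $\psi^k$ on $\BSO(n)^\wedge$.
\item There is a simply connected space $\BJ(n)$ through which the rotation action factors,
\[\BSO(n)\longrightarrow \BJ(n)\longrightarrow \BAut_1(\hE_n),\]
such that the fiber of $\BJ(n)\to\BSG(n)^\wedge$ has finite homotopy groups. In particular, over any finite complex, the oriented spherical fibration of $V$ determines $\hE_V$ up to finitely many possibilities.
\item Let $V$ and $W$ be oriented bundles of rank $n$ on a finite complex $X$. Suppose that $\dim X\le 2n-3$ if $n$ is odd, and that $\dim X\le n+2$ if $n$ is even. Then $\hE_V\simeq\hE_W$ if and only if $V$ and $W$ have the same $p$-completed stable spherical fibration and the same Euler class in $\mr H^n(X;\ZZ_p)$.
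\end{enumerate}
\end{theorem}

Parts (1) and (2) concern the whole of $\BSO(n)$, with no stable range. The bound $2n-3$ in part (3) is optimal, by Example \ref{pontryagin_example}.

Now consider a single manifold. We say that an $\EE_n$-algebra $A$ \emph{globalizes} to a connected oriented $n$-manifold $M$ if some locally constant factorization algebra on $M$ restricts to $A$ on an oriented chart. For a subring $R\subset\QQ$, an \emph{$R$-linear category} will mean a stable symmetric monoidal $\infty$-category whose mapping spectra are $R$-local. Cochain complexes over any commutative $R$-algebra are an example, and so are $R$-local spectra.

\begin{theorem}\label{manifolds}
Let $R\subset \QQ$ contain $\frac12$, and let $M$ be a closed connected oriented smooth manifold of dimension $n\ge3$.
\begin{enumerate}
\item If $M'$ is another such manifold, oriented homotopy equivalent to $M$, then the $\infty$-categories of locally constant factorization algebras on $M$ and on $M'$, with values in any $R$-linear category, are equivalent. The equivalence commutes with restriction to a chart. In particular, an $\EE_n$-algebra globalizes to $M$ if and only if it globalizes to $M'$.
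\item Every $\EE_n$-algebra in every $R$-linear category globalizes to $M$ if and only if $\chi(M)=0$ and the stable spherical fibration of $TM$ is $R$-locally trivial.
\end{enumerate}
\end{theorem}

For a topologist, Theorem \ref{main} is the real Adams conjecture at odd primes, in its unstable form, with the sphere replaced by the entire little disks operad. It also enlarges the domain of factorization homology. An $\EE_n$-algebra determines an extended field theory for framed manifolds \cite[\S4.1]{LurieTFT}. By part (2), a $p$-complete $\EE_n$-algebra can be integrated over any manifold, or family of manifolds, whose tangent bundle is merely trivialized in $\BJ(n)$.

For a physicist, Theorem \ref{manifolds} constrains every topological operator product expansion, whether or not it comes from an action functional. Whether the local operators can be defined consistently over all of spacetime depends only on the homotopy type of spacetime, although the Pontryagin classes do not. We illustrate both theorems with examples.

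\begin{example}\label{pontryagin_example}
The $k$-th Pontryagin class corresponds to $\pi_{4k-1}\SO(n)$. For odd $n\ge 2k+3$, Theorem \ref{main}(3) with $X=S^{4k}$ shows that the image of this group in $\pi_{4k-1}\Aut(\hE_n)$ is the $p$-part of the image of $J$. It is therefore cyclic, of order the $p$-part of the denominator of $B_{2k}/4k$. For $n=2k+1$, where $4k=2n-2$, the image is infinite, because it is already infinite in $\pi_{4k-1}\mr{SG}(n)$.

For instance, the generator of $\pi_3\SO(3)$, which underlies the framing anomaly of Chern--Simons theory, has infinite order on $\hE_3$. On $\hE_n$ for $n\ge4$ it has order $3$ if $p=3$, and it is trivial otherwise.
\end{example}

\begin{example}
Let $R=\ZZ[\frac12]$ and $4\le n\le7$. Below degree $8$ the only homotopy group of $\BSG_R$ is $\pi_4=\ZZ/3$, which is detected by $p_1$. So every $\EE_n$-algebra globalizes to $M$ exactly when $\chi(M)=0$ and $p_1(M)\equiv0 \bmod 3$. For $n=4,5$ the second condition always holds, by Wu's formula. Thus every $R$-linear $\EE_5$-algebra globalizes to every closed oriented $5$-manifold. Every $R$-linear $\EE_4$-algebra globalizes to $K3\,\#\,12(S^1\times S^3)$, whose first Pontryagin number is $-48$. On the other hand, some $R$-linear $\EE_7$-algebra is anomalous on $\CC\mathbb P^3\times S^1$.
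\end{example}

The closest earlier result is due to Khoroshkin and Willwacher \cite{KW}, who computed the real homotopy type of the rotation action and found that only the Euler class and the top Pontryagin class appear. Over the real numbers, Theorem \ref{manifolds} is essentially a consequence of their work; see also the equivariant formality theorem of Boavida de Brito, Cirici and Horel \cite{BCH}. These results do not show that any class acts with finite order, since $\Aut(\EE_n)$ is an infinite homotopy limit and need not commute with rationalization \cite[\S7]{KK}.

Galois actions are known on the completions of $\EE_2$ \cite{Horel}, of the framed little $2$-disks \cite{BHR, Vaintrob}, and of the unframed little $n$-disks \cite{BH}. The idea of deducing the Adams conjecture from Galois symmetry belongs to Quillen \cite{Quillen} and Sullivan \cite{Sullivan}. Sullivan treats real bundles by replacing the sphere with a complex quadric. We know of no such replacement for real configuration spaces, and we reach the orthogonal groups by a different route. Finally, Theorem \ref{manifolds} should be distinguished from the homotopy invariance of the configuration spaces of $M$ itself, which fails in general \cite{LS} and holds in bounded arity for highly connected manifolds \cite{Idrissi}.

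\subsection{Overview of the Paper}
In Section \ref{bundles_section} we describe the little disks by exit paths, in a way that is compatible with direct sums of vector spaces. For a complex vector space this description is algebraic, and in Section \ref{galois_section} we use it to construct a Galois action. We work over a field chosen so that many Galois automorphisms commute with complex conjugation.

Section \ref{rotation_section} passes from unitary to orthogonal groups. The key fact is that, at odd primes, $\coprod_d\BO(2d)$ is the quotient of $\coprod_d\BU(d)$ by complex conjugation, provided that the quotient is formed in $\EE_\infty$-spaces. In Section \ref{anomaly_section} we divide by one more Galois automorphism to obtain $\BJ(n)$, and we complete the proof of Theorem \ref{main}. Section \ref{manifold_section} assembles the primes and proves Theorem \ref{manifolds}.

\subsection{Conventions}
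Throughout, $p$ is an odd prime and $R\subset\QQ$ is a subring containing $\frac12$. Categories, operads, limits and group actions are meant in the $\infty$-categorical sense. We write $Y_R$ for localization and $Y^\wedge$ for Bousfield--Kan $p$-completion. When $\pi_1Y$ has order at most $2$, the space $Y^\wedge$ is simply connected and $Y\to Y^\wedge$ is a mod $p$ homology equivalence \cite[Ch.~VII]{BK}. We use the $\EE_\infty$-spaces
\[\mc O=\coprod_{n\ge0}\BO(n),\qquad \mc U=\coprod_{d\ge0}\BU(d),\qquad \hU=\coprod_{d\ge0}\BU(d)^\wedge,\]
whose operation is direct sum.

\section{Bundles of Little Disks Operads}\label{bundles_section}

For a Euclidean space $V$, let $\EE_V$ be its little disks operad, so that $\EE_V(k)\simeq\Conf_k(V)$ for $k\ge0$. If $\dim V\ge3$ these spaces are simply connected and of finite type. Localizing or completing them gives operads $\EE_{V,R}$ and $\hE_V$.

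\begin{definition}
An oriented vector bundle $V$ of rank $n$ on $X$ gives a family of operads $\EE_V$, classified by $X\to\BSO(n)\to\BAut_1(\EE_n)$. We write $\EE_V\simeq\EE_W$ if the two classifying maps are homotopic, and likewise after localization or completion. An \emph{$\EE_V$-algebra} in $\mc V$ is an object of $\lim_{x\in X}\Alg_{\EE_{V_x}}(\mc V)$.
\end{definition}

For the universal bundle on $\BSO(n)$ these are the framed $\EE_n$-algebras. For $V=TM$ they are the locally constant factorization algebras on $M$ \cite[\S\S5.4.2, 5.4.5]{HA}.

\begin{lemma}\label{local_lemma}
Let $\dim V=n\ge3$.
\begin{enumerate}
\item The space $\BAut_1(\EE_{n,R})$ is $R$-local, and $\BAut_1(\hE_n)$ is $p$-complete.
\item The operads $\EE_V$ and $\EE_{V,R}$ have the same algebras in any $R$-linear category. The same holds for $\EE_V$ and $\hE_V$ if the mapping spaces of the category are $p$-complete.
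\item The operad $\EE_{V\oplus\RR,R}$ is functorially determined by $\EE_{V,R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be an operad with a chosen color. The space of maps $\EE_V\to Q$ hitting that color is a limit of spaces of maps from finite products of the $\EE_V(k)$ to finite products of operation spaces of $Q$. If the operation spaces of $Q$ are local for $R$-homology, this limit is local, and it is unchanged when $\EE_V$ is replaced by $\EE_{V,R}$. The same holds for mod $p$ homology and $\hE_V$.

Taking $Q=\EE_{n,R}$ or $\hE_n$ gives (1). Taking $Q=\mr{Fun}([m],\mc V)$ for all $m$ gives (2). Finally, $\Alg_{\EE_1}(Q)$ has local operation spaces whenever $Q$ does. By additivity \cite[Theorem 5.1.2.2]{HA}, the operad $\EE_{V\oplus\RR,R}$ therefore corepresents $Q\mapsto\Map(\EE_{V,R},\Alg_{\EE_1}(Q))$ on such operads, which gives (3).
\end{proof}

\begin{remark}\label{extension_remark}
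Suppose that $Y$ is connected and $\pi_1Y$ has order at most $2$. By part (1), a map $Y\to\BAut(\hE_n)$ that is trivial on $\pi_1$ extends over $Y^\wedge$, uniquely up to contractible choice.
\end{remark}

We next describe $\EE_V$ using only the diagonals in the powers of $V$. For a finite set $S$, let $P(S)$ be the poset of partitions of $S$, where $a\le b$ if $b$ refines $a$. Common refinement makes $P(S)$ a commutative monoid, contravariantly in $S$. The space $V^S$ is stratified over $P(S)$ by the coincidences among its coordinates. Let $\Exit(V^S)$ be its category of exit paths, and define a diagram of spaces on $\mr{Fin}^{\mr{op}}\times\Delta^{\mr{op}}$ by
\[N(V)(S,[m])=\Map([m],\Exit(V^S)).\]
It maps to the nerve of $P$, which we also call $P$. Write $N(V)(a_0,\dots,a_m)$ for the fiber over a chain of partitions. We need two facts.
\begin{enumerate}
\item[(E1)] We have $N(V)(a)\simeq\Conf_{S/a}(V)$, and $N(V)(a,b)\to N(V)(a)$ is a product projection with fiber $\prod_{B\in S/a}\Conf_{B/b}(V)$. Indeed, a tubular neighborhood of the stratum $a$ is its product with the stratified space $\prod_B V^B/V$.
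\item[(E2)] The functor $\prod_i\Exit(V_i^S)\to\Exit((\bigoplus_iV_i)^S)$ is the localization at the arrows that lie over identities of $P(S)$. This holds because $\Exit$ preserves products and takes refinements to localizations \cite[\S3.3, Theorem 3.3.12]{AFR}.
\end{enumerate}

We must allow $V=\CC$, whose configuration spaces are not nilpotent, so we will work with cochains in place of completed spaces. Let $\mc C$ be the opposite of the category of $\EE_\infty$-algebras over $\overline\FF_p$. The cochain functor $C^*$ from spaces to $\mc C$ preserves finite products of spaces of finite type, and has the right adjoint $\Spec=\Map_{\mc C}(*,-)$. By Mandell's theorem \cite{Mandell}, the unit $Y\to\Spec C^*Y$ is $p$-completion when $Y$ is simply connected and of finite type. It is an equivalence when $Y$ is a finite set.

\begin{definition}
Let $\mc K=\mr{Fun}(\mr{Fin}^{\mr{op}}\times\Delta^{\mr{op}},\mc C)_{/P}$, with the symmetric monoidal structure given by the product of diagrams and the multiplication of $P$. Put $\mc X(V)=C^*N(V)\in\mc K$ and $\mc B_n=\BAut_{\mc K}(\mc X(\RR^n))$.
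\end{definition}

The maps in (E2) make $\mc X$ a lax symmetric monoidal functor $\mc O\to\mc K$.

\begin{prop}\label{monoid_prop}
The space $\mc B=\coprod_n\mc B_n$ is an $\EE_\infty$-space, and $\mc X$ defines an $\EE_\infty$-map $\mc O\to\mc B$. For $n\ge3$ there is a map $\mc B_n\to\BAut(\hE_n)$ whose restriction to $\BO(n)$ classifies the standard action.
\end{prop}

\begin{proof}
By (E1), the Segal conditions for $N(V)$ only involve pullbacks along product projections. They are therefore preserved by $\Spec C^*$. So is the fact that the degeneracies $N(V)(a)\to N(V)(a,a)$ are equivalences. Hence $\Spec\mc X(V)$ is the nerve of a diagram of categories with conservative functors to the posets $P(S)$.

By adjunction and (E2), it follows that
\[\Map_{\mc K}\Big(\mc X\big(\textstyle\bigoplus_iV_i\big),\mc X(U)\Big)\longrightarrow\Map_{\mc K}\Big(\textstyle\bigotimes_i\mc X(V_i),\mc X(U)\Big)\]
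is an equivalence for all $V_i$ and $U$. Thus, in the full suboperad of $\mc K$ on the objects $\mc X(\RR^n)$, the structure maps of $\mc X$ are universal multimorphisms. They are closed under composition, so this suboperad is a symmetric monoidal category and $\mc X$ is a symmetric monoidal functor into it. Its maximal subgroupoid is $\mc B$.

For the last claim, start from a diagram of categories $Y(S)\to P(S)$, and form a category $\mr{con}(Y)$ over $\mr{Fin}$ as follows. An object is a pair $(S,y)$ with $y\in Y(S)$ lying over the discrete partition. A morphism $(S,y)\to(S',y')$ is a map $f\colon S\to S'$ with an arrow $f^*y'\to y$. For $Y(S)=\Exit(V^S)$ this is the configuration category of $V$. Boavida de Brito and Weiss \cite[\S\S3, 7]{BW} identify it, naturally in $V$, with the restriction of the dendroidal nerve of $\EE_V$ to the simplices of $\mr{Fin}$. They also prove that this restriction is fully faithful on operads with contractible spaces of nullary and unary operations \cite[Theorem 7.5]{BW}.

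The nerve of $\mr{con}(Y)$ is again formed from that of $Y$ by pullbacks along the projections in (E1). So for $n\ge3$ the nerve of $\mr{con}(\Spec\mc X(V))$ is the levelwise completion of that of the configuration category. It therefore corresponds to $\hE_V$, and full faithfulness gives the required map.
\end{proof}

\section{The Galois Action}\label{galois_section}

The absolute Galois group of $\QQ$ will not serve our purpose, because complex conjugation commutes with nothing in it besides its own powers. We use a quotient instead. Let $\Omega\subset\CC$ be the maximal pro-$p$ Galois extension of $\QQ(\mu_p)$. It is Galois over $\QQ$ and contains $\mu_{p^\infty}$. Let $\Gamma=\mr{Gal}(\Omega/\QQ)$, and let $\kappa\colon\Gamma\to\ZZ_p^\times$ be the cyclotomic character. Write $c\in\Gamma$ for complex conjugation, $C_2$ for the subgroup it generates, and $\Gamma^+$ for its centralizer. These groups will act as discrete groups.

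\begin{lemma}\label{field_lemma}
We have $\mr H^i(\Omega;\FF_p)=0$ for $i>0$, and $\kappa(\Gamma^+)=\ZZ_p^\times$.
\end{lemma}

\begin{proof}
The field $\Omega$ has no cyclic extension of degree $p$, so $\mr H^1$ vanishes. It is algebraic over $\QQ(\mu_{p^\infty})$, so its $p$-cohomological dimension is at most one \cite[II.3.3, II.4.4]{Serre}.

Given $\sigma\in\Gamma$, the element $u=c\sigma c\sigma^{-1}$ lies in the pro-$p$ group $\ker\kappa$, and $cuc=u^{-1}$. Since $p$ is odd, $u$ has a square root $v$ in the closed subgroup it generates, and $cvc=v^{-1}$. Then
\[(v\sigma)c(v\sigma)^{-1}=v(cu)v^{-1}=vcv=c.\]
So $v\sigma\in\Gamma^+$, and $\kappa(v\sigma)=\kappa(\sigma)$.
\end{proof}

The second statement is an arithmetic counterpart of the existence of even associators \cite{Drinfeld}. The goal of this section is the following result.

\begin{theorem}\label{galois_theorem}
The group $\Gamma$ acts on the $\EE_\infty$-space $\hU$, and acts on $\pi_2\BU(1)^\wedge$ through $\kappa$. There is a $\Gamma$-invariant $\EE_\infty$-map $\hU\to\mc B$. The map $\mc U\to\hU$ is equivariant for complex conjugation, and the composites
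\[\mc U\to\hU\to\mc B\qquad\text{and}\qquad\mc U\to\mc O\to\mc B\]
agree as $C_2$-invariant $\EE_\infty$-maps.
\end{theorem}

That exit paths have an \'etale counterpart is a theme of \cite{BGH}. We only need a cohomological version, which follows from the classical comparison theorem.

\begin{definition}
Let $X$ be a topos stratified by a finite poset, for instance the topos of a stratified space or the \'etale topos of a stratified scheme. Let $\iota$ be the map to $X$ from the disjoint union of its strata, and let $T=\iota_*\iota^*$ be the resulting lax symmetric monoidal monad on the derived category of $\FF_p$-sheaves. Put
\[G(X)=\mr R\Gamma(X,T^{\bullet+1}\FF_p)\otimes\overline\FF_p.\]
\end{definition}

This is a cosimplicial $\EE_\infty$-algebra, that is, a simplicial object of $\mc C$. The base change maps $f^*T\to Tf^*$ make it functorial for stratified maps. In particular it maps to the nerve of the stratifying poset.

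\begin{lemma}\label{comparison_lemma}
Let $X$ be a finite product of $\QQ$-schemes of the form $\mr{GL}_d$, with a single stratum, or $(\mathbb A^d)^S$, stratified over $P(S)$. Then $G(X_\Omega)$ is equivalent to the cochains on the nerve of $\Exit(X(\CC))$. The equivalence is natural for stratified maps over $\QQ$, and is equivariant for complex conjugation.
\end{lemma}

\begin{proof}
The space $X(\CC)$ is conically stratified. Its constructible sheaves are therefore the functors on its exit path category, and $\iota_*$ corresponds to right Kan extension from the maximal subgroupoid; see \cite[Appendix A]{HA} and \cite{PT}. Thus $(TF)(x)$ is the limit of $F(y)$ over the space of arrows $x\to y$. Iterating this formula identifies $G(X(\CC))$ with the cochains on the nerve.

The functor $\iota_*$ preserves constructibility, and on constructible sheaves it commutes with extension of the ground field and with analytification \cite[Exp.~XVI]{SGA4}. So it remains to show that
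\begin{equation}\label{comparison}
\mr R\Gamma(X_\Omega,F)\longrightarrow\mr R\Gamma(X(\CC),F)
\end{equation}
is an equivalence for $F=T^{m+1}\FF_p$.

Let $\mc T$ be the thick subcategory generated by the constant sheaves on the closures $Z$ of the strata of $X_\Omega$. By induction on the strata, $\mc T$ contains the extension by zero of the constant sheaf on each stratum. Each $Z$ is smooth and $\mu_p\subset\Omega$, so $\mc T$ is stable under Verdier duality. Hence it also contains the direct image of the constant sheaf on each stratum. It follows that $T$ preserves $\mc T$, and we need only check \eqref{comparison} on the generators.

Each $Z$ is a product of general linear groups and an affine space. Its geometric mod $p$ cohomology is a sum of Tate twists, which are trivial over $\Omega$. The claim now follows from the Hochschild--Serre spectral sequence, Lemma \ref{field_lemma}, and Artin's comparison theorem. All the maps used are natural and commute with complex conjugation.
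\end{proof}

\begin{proof}[Proof of Theorem \ref{galois_theorem}]
Consider the maps of stacks over $\QQ$
\[[(\mathbb A^d)^S/\mr{GL}_d]\longrightarrow \mr{BGL}_d .\]
The source classifies vector bundles of rank $d$ with an $S$-indexed family of sections, and is stratified over $P(S)$. Direct sum makes these maps into a map of commutative monoids, graded by $d$ and contravariant in $S$. We regard a commutative monoid as a diagram satisfying Segal conditions. After base change to $\Omega$, the group $\Gamma$ acts on this whole diagram of stacks, and acts trivially on the stratifying posets.

Now apply $G$. By smooth base change and descent, its value on a quotient stack is computed from the nerve of the action groupoid, to whose terms Lemma \ref{comparison_lemma} applies. So the result is the diagram of cochains on the Borel constructions,
\[\mathbf X_d=C^*\big(N(\CC^d)_{h\mr U(d)}\big)\longrightarrow \mathbf B_d\times P,\qquad \mathbf B_d=C^*\BU(d).\]
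The K\"unneth theorem shows that the Segal conditions still hold. Thus $\Gamma$ acts on the map of graded commutative monoids $\mathbf X\to\mathbf B\times P$, trivially on $P$, and $c$ acts by the usual complex conjugation.

In particular $\Gamma$ acts on $\Spec\mathbf B=\hU$. A class in $\mr H^2_{\text{\'et}}(\mr B\mathbb G_{m,\Omega};\ZZ/p^s)$ induces a map $\mathbf B_1\to C^*K(\ZZ/p^s,2)$ in $\mc C$, and hence a class on $\Spec\mathbf B_1$, naturally. Applying this to the first Chern class shows that $\pi_2\BU(1)^\wedge$ is the Tate module $\ZZ_p(1)$.

For any map of commutative monoids $E\to B$ in a category with finite limits, the functor $b\mapsto E_b$ on the points of $B$ is lax symmetric monoidal. Indeed, pullback to $E$ is right adjoint to the symmetric monoidal functor of composition with $E\to B$. We obtain a $\Gamma$-invariant lax symmetric monoidal functor $\hU\to\mc K$, given by $b\mapsto\mathbf X_b$.

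Since $\BU(d)$ is simply connected, the Eilenberg--Moore theorem identifies the restriction of this functor to $\mc U$ with $V\mapsto\mc X(V)$. The identification is natural, so it respects direct sums and conjugation. Here conjugation acts through the real linear map $\CC^d\to\CC^d$, which is also what makes $\mc U\to\mc O$ invariant. Each $\BU(d)^\wedge$ is connected, so the functor takes values in $\mc B$, and its structure maps are the universal ones of Proposition \ref{monoid_prop}. It is therefore the required $\EE_\infty$-map.
\end{proof}

\section{Rotations from Unitary Symmetries}\label{rotation_section}

From now on, homotopy orbits of $\mc U$ and $\hU$ are taken in the category of $\EE_\infty$-spaces. They are quite different from the homotopy orbits of the individual spaces $\BU(d)$. Informally, they allow a group element to act on one summand of a vector bundle while leaving the others alone.

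Let $\Lambda=\ZZ/p^s$, and let $L=\mr H_*(\BU(1);\Lambda)$, with its usual basis of classes $b_i$ of degree $2i$ for $i\ge0$. Recall that
\[\mr H_*(\mc U;\Lambda)=\mr H_*(\hU;\Lambda)=\Sym_\Lambda(L),\]
where $\BU(d)$ accounts for the $d$-th symmetric power. We call $d$ the \emph{weight}. An element $\sigma\in\Gamma$ multiplies $b_i$ by $\kappa(\sigma)^i$.

\begin{lemma}\label{orbit_lemma}
Let $H$ be an abelian group mapping to $\Gamma$, and let $\mc A=\hU_{hH}$. Alternatively, let $H=C_2$ and $\mc A=\mc U_{hC_2}$. The parts $\mc A_d$ of weight $d$ are connected, and there is a natural $\EE_\infty$-map $\mc A\to\mr BH$ inducing $\pi_1\mc A_d\cong H$ for $d\ge1$. For the universal covers there are spectral sequences of $\Lambda[H]$-modules
\[E^2=\pi_*\,\mathbb L\Sym^d_{\Lambda[H]}(L)\ \Longrightarrow\ \mr H_*(\widetilde{\mc A}_d;\Lambda),\]
on which the stabilization map $\widetilde{\mc A}_d\to\widetilde{\mc A}_{d+1}$ induces multiplication by $b_0$.
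\end{lemma}

Here $\mathbb L\Sym^d$ is the symmetric power, derived by means of simplicial free resolutions.

\begin{proof}
We treat $\hU$; the other case is identical. Write $\mc A$ as the realization of the bar construction, whose $q$-simplices are the coproduct of copies of $\hU$ indexed by $H^q$. Coproducts of $\EE_\infty$-spaces are restricted products, and realizations are computed in spaces. In each simplicial degree all components are simply connected. Collapsing them gives a $2$-connected map from $\mc A_d$ to the $d$-th symmetric product of $\mr BH$, whose fundamental group is $H$ for $d\geq 1$. Summation in the simplicial abelian group $\mr BH$ gives the map $\mc A\to\mr BH$.

Pull back $\mr EH\to\mr BH$ in each simplicial degree. This gives a simplicial $\EE_\infty$-space whose part of weight $0$ is $H$ and whose part of weight $d\ge1$ realizes to $\widetilde{\mc A}_d$. By the K\"unneth theorem, the homology of its $q$-simplices is the symmetric algebra over $\Lambda[H]$ on the part of weight one. The simplicial operators are maps of $\Lambda[H]$-algebras. In weight one we have the universal cover of the ordinary Borel construction on $\BU(1)^\wedge$, so the homology there is the bar resolution of the $\Lambda[H]$-module $L$. The skeletal filtration now gives the spectral sequence. Stabilization adds a vertex of weight one, whose class is $b_0$.
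\end{proof}

Put $\mc W=\mc U_{hC_2}$ and $\hW=\hU_{hC_2}$. Forgetting the complex structure gives an $\EE_\infty$-map $\mc W\to\mc O$. It sends the generator of $\pi_1\mc W_d$ to a reflection. Define
\[\mc W(2d)=\widetilde{\mc W}_d,\qquad \mc W(2d+1)=\mc W_d,\]
and define $\hW(n)$ likewise. There are maps $\mc W(n)\to\BSO(n)$, where for odd $n$ we use the map $\BO(2d)\to\BSO(2d+1)$ given by $V\mapsto V\oplus\det V$.

\begin{prop}\label{orthogonal_prop}
For $n\ge2$, the maps $\hW(n)\leftarrow\mc W(n)\to\BSO(n)$ are mod $p$ homology equivalences.
\end{prop}

\begin{proof}
Since $p$ is odd, $\FF_p[C_2]=\FF_p\times\FF_p$. Accordingly $L=L^+\oplus L^-$, where the summands are spanned by the $b_i$ with $i$ even and with $i$ odd. This module is projective, so Lemma \ref{orbit_lemma} gives
\[\mr H_*(\mc W(2d);\FF_p)=\Sym^d(L^+)\oplus\Sym^d(L^-)=\mr H_*(\hW(2d);\FF_p).\]
The two summands have the Poincar\'e series of $\FF_p[p_1,\dots,p_d]$ and of $e\cdot\FF_p[p_1,\dots,p_d]$, whose sum is $\mr H^*(\BSO(2d);\FF_p)$. The map to $\BSO(2d)$ is surjective on homology, because the map from the classifying space of the maximal torus factors through it. Hence it is an isomorphism. Taking coinvariants for $C_2$ shows that $\mc W_d\to\BO(2d)$ is a mod $p$ homology equivalence. So is $\BO(2d)\to\BSO(2d+1)$, since its fiber is $\RR\mathbb P^{2d}$.
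\end{proof}

By Theorem \ref{galois_theorem}, the map $\mc W\to\mc O\to\mc B$ extends over $\hW$. We obtain maps $\hW(n)\to\mc B_n$. For $n=2d+1$ we mean the composite
\begin{equation}\label{odd_map}
\hW(2d+1)\longrightarrow\mc B_{2d}\times\mr BC_2=\mc B_{2d}\times\BO(1)\longrightarrow\mc B_{2d}\times\mc B_1\longrightarrow\mc B_{2d+1}.
\end{equation}
On $\mc W(n)$ these maps factor through $\BSO(n)$, so they are trivial on fundamental groups. By Proposition \ref{monoid_prop} and Remark \ref{extension_remark}, for $n\ge3$ they give
\begin{equation}\label{action_map}
\BSO(n)^\wedge\simeq\hW(n)^\wedge\longrightarrow\BAut(\hE_n),
\end{equation}
and this map classifies the rotation action.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Multiplication is a homomorphism $C_2\times\Gamma^+\to\Gamma$. So $\Gamma^+$ acts on $\hW$, leaving invariant the maps to $\mc B$ and to $\mr BC_2$. It therefore acts on $\BSO(n)^\wedge$, leaving \eqref{action_map} invariant. The completed framed little disks operad is the operad assembled from the family \eqref{action_map}, in the sense of \cite[\S2.3.4]{HA}. Hence $\Gamma^+$ acts on it.

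The map $(\BU(1)^\wedge)^d\to\hW(n)$ is equivariant. So $\sigma\in\Gamma^+$ restricts to multiplication by $\kappa(\sigma)$ on the completed maximal torus, which is the defining property of an unstable Adams operation $\psi^{\kappa(\sigma)}$. Every unit occurs, by Lemma \ref{field_lemma}.
\end{proof}

\section{The Universal Framing Anomaly}\label{anomaly_section}

Choose $\sigma\in\Gamma^+$ such that $r=\kappa(\sigma)$ is a topological generator of $\ZZ_p^\times$. Let $H=C_2\times\ZZ$ act through $c$ and $\sigma$, and put $\mc J=\hU_{hH}=\hW_{h\ZZ}$.

\begin{definition}
For $d\ge1$, let $\mc J(2d)$ and $\mc J(2d+1)$ be the covers of $\mc J_d$ corresponding to the subgroups $1$ and $C_2$ of $H$. Put
\[\BJ(n)=\mc J(n)^\wedge,\qquad \BJ=\big(\operatorname*{colim}_d\mc J(2d+1)\big)^\wedge .\]
\end{definition}

The map $\hW\to\mc B$ extends over $\mc J$. Repeating \eqref{odd_map} and \eqref{action_map}, we obtain for $n\ge3$ the factorization
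\begin{equation}\label{factorization}
\BSO(n)^\wedge\longrightarrow\BJ(n)\longrightarrow\BAut_1(\hE_n)\longrightarrow\BSG(n)^\wedge,
\end{equation}
where the last map is restriction to arity two. The remaining parts of Theorem \ref{main} come down to the following.

\begin{theorem}\label{J_theorem}
Let $n\ge3$.
\begin{enumerate}
\item The fiber of $\BJ(n)\to\BSG(n)^\wedge$ has finite homotopy groups.
\item Let $X$ be a finite complex, of dimension at most $2n-3$ if $n$ is odd and at most $n+2$ if $n$ is even. Two maps $X\to\BSO(n)^\wedge$ become homotopic in $\BJ(n)$ if they become homotopic in $\BSG^\wedge$ and have the same Euler class.
\end{enumerate}
\end{theorem}

The argument has three steps. We first identify the $E^2$-page of Lemma \ref{orbit_lemma} with the homology of a Koszul complex. Its torsion-free part accounts only for the powers of the Euler class, or of the top Pontryagin class, and this gives (1). The same complex tells us how quickly $\BJ(n)$ approaches $\BJ$. Finally we show that $\BSO^\wedge\to\BJ$ annihilates the kernel of the $J$-homomorphism.

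Consider the differential graded algebras
\[K^\pm=\ZZ_p[t^{\pm1}][b_i]\otimes\textstyle\bigwedge(\beta_i),\qquad \partial\beta_i=(t-r^i)\,b_i .\]
The index $i\ge0$ is even for $K^+$ and odd for $K^-$. The generators have weight one, with $|b_i|=2i$ and $|\beta_i|=2i+1$. Write $K^\pm_d$ for the part of weight $d$.

\begin{lemma}\label{koszul_lemma}
Let $d\ge1$.
\begin{enumerate}
\item The spectral sequence for $\mc J(2d)$ is the sum of its two $C_2$-eigenspaces, whose $E^2$-pages are $\mr H_*(K^\pm_d\otimes\Lambda)$. The positive one converges to $\mr H_*(\mc J(2d+1);\Lambda)$.
\item The homology of $K^\pm_d$ is finitely generated over $\ZZ_p$ in each degree. Modulo torsion it has the classes $b_i^d$ as a basis.
\item In degrees at most $3$, the homology of $K^+_d\otimes\FF_p$ is spanned by $b_0^d$. In degrees at most $2d+3$, the homology of $K^-_d\otimes\FF_p$ is spanned by $b_1^d$.
\end{enumerate}
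\end{lemma}

\begin{proof}
We have $\Lambda[H]=\Lambda[t^{\pm1}]\times\Lambda[t^{\pm1}]$. Over the corresponding factor, $L^\pm$ is the sum of the modules $\Lambda[t^{\pm1}]/(t-r^i)$, and so has a free resolution $F_1\to F_0$ with bases $\beta_i$ and $b_i$. Its derived symmetric algebra is
\[\Sym(F_0)\otimes^{\mathbb L}_{\Sym(F_1)}\Lambda[t^{\pm1}],\]
which is computed by the Koszul complex $K^\pm\otimes\Lambda$. This proves (1).

Split $K^\pm_d$ according to the number $m_i$ of factors with index $i$, and let $I=\{i:m_i>0\}$. The corresponding summand is the ordinary Koszul complex of the elements $t-r^i$ for $i\in I$, shifted up by $\sum 2im_i$. Only finitely many summands meet each degree. The homology of a summand is killed by each of these elements, so it is finitely generated over $\ZZ_p$. If $I$ contains two indices $i\neq j$, it is killed by $r^i-r^j\ne0$, and so is finite. If $I=\{i\}$, it is $\ZZ_p\cdot b_i^d$. This proves (2).

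For (3), every summand of $K_d^+$ other than that of $b_0^d$ begins in degree at least $4$. Every summand of $K_d^-$ other than that of $b_1^d$ begins in degree at least $2d+4$.
\end{proof}

\begin{example}
For $d=1$ nothing is identified: $\mc J_1$ is an ordinary Borel construction, and $\BJ(3)\simeq\BSO(3)^\wedge$. For $d=2$ the degree $4$ homology of the Koszul complexes has two generators. The class $b_1^2$, dual to the Euler class, generates a copy of $\ZZ_p$. The class $b_0b_2$, which detects $p_1$, generates
\[\ZZ_p[t^{\pm1}]/(t-1,\,t-r^2)=\ZZ_p/(r^2-1).\]
This is the $p$-part of $\ZZ/24$.
\end{example}

\begin{prop}\label{stability_prop}
If $n\ge 3$ is odd, the map $\BJ(n)\to\BJ$ is $(2n-2)$-connected. If $n\ge4$ is even, the map $\BJ(n)\to\BJ\times K(\ZZ_p,n)$ is $(n+3)$-connected, where the second component is the Euler class, pulled back from $\BSG(n)^\wedge$.
\end{prop}

\begin{proof}
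All the spaces are simply connected and $p$-complete, so we may argue with mod $p$ homology. Multiplication by $b_0$ is an injection $K_d^+\otimes\FF_p\to K^+_{d+1}\otimes\FF_p$. Its cokernel is spanned by the monomials with $d+1$ factors, none of which is $b_0$. At most one factor is $\beta_0$, of degree $1$, and the others have degree at least $4$. So the cokernel vanishes in degrees at most $4d$. By the relative spectral sequence, so does the relative homology of $\mc J(2d+1)\to\mc J(2d+3)$. This proves the first claim.

Now let $n=2d\ge4$, and consider degrees at most $n+3$, noting that $n+3<4d$. The positive eigenspace of $\mr H_*(\BJ(n))$ maps isomorphically to $\mr H_*(\BJ)$, and the negative eigenspace maps to zero. By Lemma \ref{koszul_lemma}(3), the negative eigenspace is spanned by $b_1^d$. The Euler class takes a nonzero value on $b_1^d$, as one sees on $\BSO(n)$. Finally, $\BJ$ is $3$-connected by Lemma \ref{koszul_lemma}(3), and the reduced homology of $K(\ZZ_p,n)$ in this range is $\FF_p$ in degree $n$. So the map to the product is a homology isomorphism through degree $n+3$.
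\end{proof}

We will use the classical description of the kernel of $J$: for a finite complex $X$,
\begin{equation}\label{adams}
\ker\big([X,\BSO^\wedge]\to[X,\BSG^\wedge]\big)=(\psi^r-1)[X,\BSO^\wedge].
\end{equation}
See \cite{Adams, Sullivan} and \cite[Ch.~V]{May}.

\begin{prop}\label{stable_prop}
The maps $\BSO(n)^\wedge\to\BJ$ factor through a map $q\colon\BSO^\wedge\to\BJ$. Two maps from a finite complex to $\BSO^\wedge$ that agree in $\BSG^\wedge$ also agree in $\BJ$.
\end{prop}

\begin{proof}
Let $\hW_\infty$ and $\mc J_\infty$ be the colimits of the stabilization maps. By the group completion theorem \cite{RW}, their maps to the unit components of the group completions of $\hW$ and $\mc J$ are acyclic. Their fundamental groups are abelian, so these maps are equivalences. Hence $\hW_\infty\to\mc J_\infty$ is an infinite loop map, invariant under $\sigma$.

Pass to the completions of the universal covers. A connected double cover of an $H$-space is a mod $p$ homology equivalence, so the target becomes $\BJ$. By Proposition \ref{orthogonal_prop} the source becomes $\BSO^\wedge$, with its Whitney sum. This identification is compatible with those for $\BSO(n)$, since $V\mapsto V\oplus\det V$ is a retraction of $\BO$ onto $\BSO$. We obtain an $H$-map $q$ with $q\sigma\simeq q$.

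The element $\sigma$ multiplies the homology of $\BU^\wedge$ in degree $2i$ by $r^i$, and this homology surjects onto that of $\BSO^\wedge$. So $\sigma$ and $\psi^r$ have the same effect on $\mr H^*(\BSO;\ZZ_p)$. This cohomology is torsion-free, so the Pontryagin character detects self-maps of $\BSO^\wedge$, and $\sigma\simeq\psi^r$. Thus $q$ annihilates the image of $\psi^r-1$, and we conclude by \eqref{adams}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{J_theorem}]
Part (2) is the combination of Propositions \ref{stability_prop} and \ref{stable_prop}.

For part (1), let $\nu=n$ if $n$ is even and $\nu=2n-2$ if $n$ is odd. By Lemma \ref{koszul_lemma}, the mod $p$ homology of $\BJ(n)$ is finite in each degree. So its homotopy groups and $\ZZ_p$-cohomology groups are finitely generated over $\ZZ_p$. By the same lemma, the order of $\mr H_i(\BJ(n);\ZZ/p^s)$ is bounded independently of $s$ unless $\nu$ divides $i$, in which case it is at most a constant times $p^s$. Hence $\mr H^i(\BJ(n);\ZZ_p)$ has rank at most one if $\nu$ divides $i$, and rank zero otherwise.

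It is classical that $\BSG(n)$ is rationally $K(\QQ,\nu)$, with generator restricting to a nonzero multiple of the Euler class or of the top Pontryagin class of $\BSO(n)$. By \eqref{factorization}, all powers of this generator are nonzero on $\BJ(n)$. So $\BJ(n)\to\BSG(n)^\wedge$ is an isomorphism on $\mr H^*(-;\ZZ_p)$ modulo finite groups. By the Serre spectral sequence, the reduced $\ZZ_p$-cohomology of its fiber is finite in each degree. The fiber is nilpotent and $p$-complete, so its homotopy groups are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Part (2) follows from \eqref{factorization} and Theorem \ref{J_theorem}(1), since a map from a finite complex to $\BSG(n)^\wedge$ then has only finitely many homotopy classes of lifts to $\BJ(n)$. In part (3), sufficiency is Theorem \ref{J_theorem}(2), and necessity follows by restricting to arity two.
\end{proof}

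\section{Globalization on a Manifold}\label{manifold_section}

It remains to assemble the equivalences at the various primes. Some care is needed, because $\BAut_1(\EE_{n,R})$ need not be of finite type. We use two known facts.

First, for an operad $Q$ with contractible $Q(0)$ and $Q(1)$, the space $\Map(\EE_n,Q)$ is the limit of the spaces of maps between the truncations to arity at most $k$. Each of these is built naturally from the spaces $Q(j)$ by finitely many homotopy pullbacks, since the symmetric groups act freely on the compact Fulton--MacPherson spaces. See \cite[\S10]{FTW}, \cite{GW} and \cite[\S7]{KK}. Localization and completion commute with the components of such pullbacks of nilpotent spaces of finite type \cite{MP}. Consequently the space
\[B_k=\BAut_1\big((\EE_{n,R})_{\le k}\big)\]
is of finite type over $R$, and its completions and its rationalization are the corresponding spaces for $\hE_n$ and $\EE_{n,\QQ}$. Moreover, $\BAut_1(\EE_{n,R})$ is the universal cover of $\lim_kB_k$.

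Second, Fresse, Turchin and Willwacher \cite{FTW} identify $\pi_i\Aut(\EE_{n,\QQ})$, for $i>0$, with the homology of Kontsevich's complex of connected graphs whose vertices are at least bivalent. This homology has two parts. The first is spanned by the cycles of length $j\equiv 2n+1 \bmod 4$, in degree $n-j$. The second comes from graphs whose vertices are at least trivalent, and lies in degrees at least $2n-3$ when $n\ge3$. In particular,
\begin{equation}\label{vanishing}
\pi_i\Aut(\EE_{n,\QQ})=0\qquad\text{for even $n\ge4$ and even $i$ with $0<i\le n$.}
\end{equation}

\begin{lemma}\label{hasse_lemma}
Let $n\ge4$ be even, let $R\ne\QQ$, and let $X$ be a finite complex of dimension at most $n+1$. Two maps $X\to\BSO(n)_R$ that agree in $D=\BSG_R\times K(R,n)$ also agree in $\BAut_1(\EE_{n,R})$.
\end{lemma}

\begin{proof}
The two maps define a map from $X$ to $Y=\BSO(n)_R\times_D\BSO(n)_R$. This space is simply connected and of finite type over $R$. Its rational cohomology is a polynomial ring on the Euler class and two sets of Pontryagin classes, and so lies in even degrees. A homology decomposition provides a simply connected finite complex $Z$ of dimension at most $n+2$ and a map $Z\to Y$, such that $\mr H_i(Z;R)$ maps isomorphically for $i\le n+1$ and vanishes for larger $i$. The map from $X$ lifts to $Z_R$. So it suffices to show that the two based maps $f,g\colon Z\to\BAut_1(\EE_{n,R})$ are homotopic.

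By Theorem \ref{J_theorem}(2), they become homotopic in $\BAut_1(\hE_n)$ for every prime $p$ not invertible in $R$. Sullivan's Hasse principle states that maps from a finite complex to a simply connected space of finite type over $R$ are determined by their completions at these primes; see \cite{Sullivan} and \cite[\S13.1]{MP}. Hence $f$ and $g$ become homotopic in every $B_k$.

The remaining obstruction lies in $\lim^1_kG_k$, where $G_k=\pi_1(\Map_*(Z,B_k),f)$. Each $G_k$ is a nilpotent $R$-local group, with a natural finite filtration whose layers are subquotients of the finitely generated $R$-modules $\widetilde{\mr H}^i(Z;\pi_{i+1}B_k)$. Rationally, only even $i$ with $0<i\le n$ contribute. For these $i$, the tower of finite-dimensional vector spaces $\pi_{i+1}B_k\otimes\QQ$ has limit zero by \eqref{vanishing}, and so it is pro-zero. Therefore, for $k'\gg k$, the image of $G_{k'}$ lies in the torsion subgroup of $G_k$, which is finite.

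The tower thus satisfies the Mittag-Leffler condition, and $\lim^1_kG_k$ is trivial. So $f$ and $g$ are based homotopic in $\lim_kB_k$, and the homotopy lifts to the universal cover.
\end{proof}

\begin{prop}\label{local_prop}
Let $V$ and $W$ be oriented bundles of rank $n\ge3$ on a finite complex $X$ of dimension at most $n$. Then $\EE_{V,R}\simeq\EE_{W,R}$ if and only if $V$ and $W$ agree in $\BSG_R$ and have the same Euler class in $\mr H^n(X;R)$.
\end{prop}

\begin{proof}
Necessity follows by restricting to arity two. For sufficiency we may assume $R\ne\QQ$, since hypotheses that hold over $\QQ$ also hold over $\ZZ_{(p)}$ for large $p$. For even $n$, apply Lemma \ref{hasse_lemma}. For $n=3$ there is nothing to prove, since $\BSO(3)_R$ is $3$-connected.

Let $n\ge5$ be odd. The fiber of $\BSO(n-2)_R\to\BSO(n)_R$ is $S^{2n-3}_R$. So both bundles lift to $\BSO(n-2)_R$, and hence to maps $X\to\BSO(n-1)_R$ with vanishing Euler class. Apply Lemma \ref{hasse_lemma} in rank $n-1$, followed by Lemma \ref{local_lemma}(3).
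\end{proof}

\begin{proof}[Proof of Theorem \ref{manifolds}]
Let $f\colon M\to M'$ be an oriented homotopy equivalence. The bundles $TM$ and $f^*TM'$ have the same stable spherical fibration by a theorem of Atiyah \cite{Atiyah}. They have the same Euler class because $\chi(M)=\chi(M')$. By Proposition \ref{local_prop}, their families of localized operads are equivalent. We may take the equivalence to be the identity over a base point, since $\BAut_1(\EE_{n,R})$ is simply connected. Part (1) now follows from Lemma \ref{local_lemma}(2). Comparing $TM$ with the trivial bundle in the same way proves that the conditions in part (2) are sufficient.

To see that they are necessary, we use the universal example. Let $\mc V$ be the category of presheaves of $R$-local spectra on the symmetric monoidal envelope of $\EE_n$, with Day convolution. Its tautological $\EE_n$-algebra $A$ has mapping spectra
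\[\mr{map}(A^{\otimes k},A)\simeq\Sigma^\infty_+\EE_n(k)_R .\]
The cases $k=0,1$ show that $A$, as an object under the monoidal unit, has a contractible space of automorphisms. So if $A$ globalizes to $M$, the underlying family of objects is constant. The binary operations then give maps
\[\Sigma^\infty_+S(T_xM)_R\longrightarrow\Sigma^\infty_+S^{n-1}_R,\]
continuously in $x\in M$. They are equivalences, because this is so at the base point.

Project to the top cell, to get a map to $\mathbb S_R^{n-1}$. This gives a class in $\mr H^{n-1}(S(TM);R)$ that restricts to a generator on each fiber, so the Euler class vanishes and $\chi(M)=0$. Restricting the same map to $\Sigma^{-1}\mathbb S_R^{T_xM}$, which is the fiber of the augmentation $\Sigma^\infty_+S(T_xM)_R\to\mathbb S_R$, trivializes the $R$-local stable spherical fibration of $TM$.
\end{proof}

\begin{remark}
We have proved nothing at the prime $2$. Oddness is used in an essential way both to find Galois automorphisms commuting with conjugation (Lemma \ref{field_lemma}) and to recover the orthogonal groups (Proposition \ref{orthogonal_prop}). We do not claim that the range in Theorem \ref{main}(3) is optimal for even $n$. Finally, the equivalence in Theorem \ref{manifolds}(1) depends on choices, and we do not claim that it preserves factorization homology.
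\end{remark}

\end{document}
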